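\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\nn}{\mathbf{n}}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Spheroids of small eccentricity are determined by their resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $E$ denote a prolate or oblate spheroid in $\RR^3$ of sufficiently small eccentricity. We prove that every
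smooth, connected obstacle with the same Dirichlet scattering resonances as $E$ is congruent to $E$. No
symmetry, convexity or analyticity is assumed of the obstacle. The theorem extends the resonant rigidity of the
ball, due to Hassell and Zworski, and appears to give the first connected obstacles other than balls which are
determined by their resonances among all smooth, connected obstacles.
\end{abstract}

\section{Introduction}

\subsection{The inverse resonance problem}
Let $\OO\subset\RR^3$ denote an obstacle, by which we mean the closure of a bounded open set which has smooth
boundary and connected exterior. Let $\Delta_{\OO}$ be the Dirichlet Laplacian on $\RR^3\setminus\OO$. The
resolvent
$$
(-\Delta_{\OO}-\lambda^2)^{-1}:L^2_{\rm comp}\longrightarrow L^2_{\rm loc}
$$
continues meromorphically from the half-plane $\Im\lambda>0$ to $\CC$. Its poles, which we always count with
multiplicity, are the \emph{resonances} of $\OO$. Up to a factor $\pm i$ they are the eigenvalues of the
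generator of the Lax--Phillips semigroup \cite{LP}, and they play the role for an exterior domain that the
eigenvalues of the Laplacian play for a bounded one. Two obstacles with the same resonances are called
\emph{isoresonant}. The exterior form of Kac's question asks whether isoresonant obstacles are congruent.

\subsection{Known results}
Hassell and Zworski \cite{HaZw} proved that a ball in $\RR^3$ is determined by its Dirichlet resonances. They
used the Hadamard factorization of the scattering determinant to show that certain heat coefficients are
resonance invariants, and then observed that the ball is extremal for them. Christiansen \cite{Chr} treated the
Neumann condition in all odd dimensions, with related results for unions of equal balls. Zelditch \cite{Zel}
used wave invariants to recover a mirror symmetric pair of analytic obstacles in the plane, within a class of
such pairs. More is known if the data are enlarged. Zworski \cite{Zw01} showed that the singular part of the
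scattering matrix at one pole determines the obstacle, and Hassell and Zelditch \cite{HaZe} proved a
compactness theorem for plane obstacles with a given scattering phase. See \cite{DH} for a survey.

For bounded plane domains, Watanabe \cite{Wat} found spectrally determined ovals as extremals of heat
coefficients, and Hezari and Zelditch \cite{HeZe} proved that ellipses of small eccentricity are spectrally
determined among all smooth domains.

\subsection{Non-spherical obstacles}
To our knowledge, it has remained open whether any connected obstacle other than a ball is determined by its
resonances among smooth, connected obstacles. The natural candidates are the spheroids
$$
E_\eps=\Big\{x\in\RR^3:\ x_1^2+x_2^2+\frac{x_3^2}{1+\eps}\le 1\Big\},
$$
which are prolate for $\eps>0$ and oblate for $\eps<0$. The methods mentioned above do not apply to them. The
exterior of a convex body has no periodic rays, so there are no wave invariants and no length spectrum to work
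with, and no extremal property of the heat coefficients is known which singles out $E_\eps$. One is led to use
individual resonances. These are eigenvalues of a non-self-adjoint operator, and for fixed $\eps\neq0$ the high
resonances of $E_\eps$ are not small perturbations of those of the ball.

\subsection{Our results}
We prove that there is an $\eps_0>0$ such that, for every $|\eps|<\eps_0$, any connected obstacle isoresonant to
$E_\eps$ is congruent to $E_\eps$; see Theorem \ref{main}.

As in \cite{HeZe}, we first use heat coefficients to show that an isoresonant obstacle is a small perturbation
$\eta$ of the model. A combination $\JJ$ of these coefficients is then strictly convex in $\eta$, modulo
translations and dilations. The spheroid need not be a critical point of $\JJ$, and the main work is to show that
the first variation of $\JJ$ is nevertheless negligible. For this we construct a sequence of double resonances of
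$E_\eps$, one for each azimuthal number $m\ge1$, each of which is quantitatively isolated from all other
resonances; see Proposition \ref{isolated}. No values of $\eps$ have to be excluded, because these resonances are
separated from their neighbours by modulus and argument together. We then expand the first variation of $\JJ$ in
a rapidly convergent series of first variations of these resonances.

\subsection{Outline of the paper}
Section 2 fixes notation and collects facts about the scattering determinant, Bessel functions and heat
coefficients. In section 3 we reduce the problem to an estimate for the first variation of $\JJ$. In section 4 we
diagonalize the scattering matrix of a spheroid and derive a transport equation for its eigenvalues. The isolated
resonances are constructed in section 5, and the main theorem is proved in section 6.

\section{Background material}

\subsection{Basic notation}
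For a closed surface $\Sigma\subset\RR^3$ we write $|\Sigma|$ for the area, $\chi$ for the Euler characteristic,
$\nn$ for the outer unit normal, and $L=d\nn$ for the shape operator. The principal curvatures are
$\kappa_1,\kappa_2$, and we set
$$
H=\kappa_1+\kappa_2,\qquad W(\Sigma)=\int_\Sigma(\kappa_1-\kappa_2)^2\,dS .
$$
The boundary of a connected obstacle is connected, since its exterior is connected.

Points of the unit sphere $\Sp$ are denoted by $\omega$. We let $\phi$ be the azimuthal angle and put
$$
t=\omega_3,\qquad y=1-t^2,\qquad q=1+\eps y .
$$
The pairing $\langle f,g\rangle=\int_{\Sp}fg\,d\omega$ is \emph{bilinear}; transposes and symmetry of operators
refer to it. An unlabelled norm is that of $L^2(\Sp)$, or the corresponding operator norm. We parametrize
$\partial E_\eps$ by $X_\eps(\omega)=(\omega_1,\omega_2,\sqrt{1+\eps}\,t)$. Then
\begin{equation}\label{geom}
dS=\sqrt q\,d\omega,\qquad X_\eps\cdot\nn=\sqrt{\frac{1+\eps}{q}},\qquad
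\partial_\eps X_\eps\cdot\nn=\frac{t^2}{2(1+\eps)}\,X_\eps\cdot\nn .
\end{equation}
The positive constants $c$, $C$, and all implied constants, are independent of $\eps$, of the unknown obstacle,
and of the indices $j,k,\ell,m$ used below. The parameter $\eps$ is real unless otherwise stated.

\subsection{Scattering determinant}
Let $X:\Sp\to\partial\OO$ be a smooth parametrization and let $\Re\sigma>0$. Let $V_X(\sigma)$ and
$\EE_X(\sigma)$ be the operators on $\Sp$ with kernels
$$
\frac{e^{-\sigma|X(\omega)-X(\omega')|}}{4\pi|X(\omega)-X(\omega')|}\qquad\text{and}\qquad
e^{\sigma X(\omega)\cdot\omega'},
$$
and let $\Ra f(\omega)=f(-\omega)$. Set
$$
\KK_X(\sigma)=\frac{\sigma}{8\pi^2}\,\EE_X^{\,t}V_X^{-1}\EE_X,\qquad T_X=\KK_X\Ra,\qquad
F_X(\sigma)=\det(I+T_X(\sigma)).
$$
Writing the scattered wave as a single layer potential, one sees that $I+T_X(\sigma)$ is the scattering matrix
$\mathcal S(\lambda)$ at $\lambda=i\sigma$. Consequently, the resonances are the points $-i\sigma$, where $\sigma$
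runs over the zeros of $F_X$ in $\Re\sigma>0$, and the multiplicities agree; see \cite[Chapter V]{LP} and
\cite[Chapters 3 and 4]{DZ}. The operator $\KK_X$ is symmetric, depends only on $\OO$, and satisfies
\begin{equation}\label{scaling}
\KK_{aX}(\sigma)=\KK_X(a\sigma)\qquad(a>0).
\end{equation}
Part (b) of the next lemma is Hadamard's variational formula; compare \cite{HR}.

\begin{lem}\label{holo}
{\rm (a)} Let $\Lambda=\{|\arg\sigma|\le\alpha,\ |\sigma|\ge s_0\}$, where $\alpha<\pi/2$ and $s_0>0$. There is a
ball about $X_0$ in $C^1(\Sp,\CC^3)$ to which $\KK_X(\sigma)$ extends, for $\sigma\in\Lambda$, as a holomorphic
function of $(X,\sigma)$ with trace norm at most $Ce^{C|\sigma|}$.

{\rm (b)} Along a smooth family of real parametrizations,
$$
\langle\dot\KK f,f\rangle=\frac{\sigma}{8\pi^2}\int_{\partial\OO}(\dot X\cdot\nn)\,g^2\,dS,
\qquad\text{where}\quad g\,dS=(V_X^{-1}\EE_Xf)\,d\omega .
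$$
\end{lem}

\begin{proof}
By Green's formula,
$\langle V_X^{-1}\psi,\psi\rangle=\int_{\RR^3}(\nabla u\cdot\nabla u+\sigma^2u^2)$, where $u\in H^1(\RR^3)$ solves
$\Delta u=\sigma^2u$ off $\partial\OO$ and $u\circ X=\psi$. Pull this problem back by $x\mapsto|x|X(x/|x|)$. The
coefficients of the resulting form are holomorphic in $X\in C^1$ and are uniformly close to the Euclidean ones.
Since
$$
\Re\Big(\bar\sigma\int(|\nabla u|^2+\sigma^2|u|^2)\Big)=\Re\sigma\int(|\nabla u|^2+|\sigma|^2|u|^2),
$$
the Lax--Milgram lemma applies for $\sigma\in\Lambda$ and $X$ in a fixed complex ball. Thus
$V_X^{-1}:H^{1/2}\to H^{-1/2}$ extends holomorphically, with a bound polynomial in $|\sigma|$. The operator
$\EE_X:L^2\to H^1$ is holomorphic with Hilbert--Schmidt norm at most $Ce^{C|\sigma|}$. This proves (a).

For (b), take $\psi=\EE_Xf$. Inside $\OO$ the solution is the fixed function
$v(x)=\int e^{\sigma x\cdot\omega'}f(\omega')\,d\omega'$. Let $u$ now denote the exterior solution, so that
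$g=v_\nn-u_\nn$, and put $\beta=\dot X\cdot\nn$. The motion of the boundary changes the integral at the rate
$\int\beta(v_\nn^2-u_\nn^2)\,dS$. Since $\dot u=\beta g$ on the boundary, the variation of $u$ contributes
$-2\int\beta g\,u_\nn\,dS$. The sum is $\int\beta g^2dS$.
\end{proof}

\subsection{Resonances of the ball}
Throughout, $\nu=\ell+\frac12$. For the unit ball, $T(\sigma)$ acts on spherical harmonics of degree $\ell$ as the
scalar $\mu_\ell(\sigma)=(-1)^\ell\pi I_\nu(\sigma)/K_\nu(\sigma)$. One has
$$
1+\mu_\ell(\sigma)=e^{2\sigma}\,\frac{\theta_\ell(-\sigma)}{\theta_\ell(\sigma)},
$$
where $\theta_\ell$ is the reverse Bessel polynomial of degree $\ell$, whose zeros lie in the left half-plane. For
example, $\theta_1(\sigma)=1+\sigma$. Filaseta and Trifonov \cite{FT} proved that every $\theta_\ell$, $\ell\ge1$,
is irreducible over $\mathbb{Q}$. Hence the zeros of $1+\mu_\ell$ are simple, and no two of these functions have a
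common zero.

Debye's expansions \cite[Chapter 10]{Olv} give, uniformly for $|\arg w|\le\pi/4$,
\begin{equation}\label{debye}
\mu_\ell(\nu w)=(-1)^\ell e^{2\nu\Theta_\nu(w)},\qquad \Theta_\nu=\xi+O(\nu^{-2}),\qquad
\xi(w)=\sqrt{1+w^2}+\log\frac{w}{1+\sqrt{1+w^2}} .
\end{equation}
The function $\Theta_\nu$ is holomorphic and is real for $w>0$. Since $\xi'(w)=\sqrt{1+w^2}/w$, the function $\xi$
has exactly one positive zero, namely $w_0=0.662\ldots$. We put $w_1=\pi/(2\xi'(w_0))=0.867\ldots$, and we let
$k_\ell=1$ for even $\ell$ and $k_\ell=2$ for odd $\ell$. Finally, let
$$
Q_m=\{z:\ m/2<\Re z<m,\ \ 0<\Im z<3\}.
$$

\begin{lem}\label{ball}
For each $\ell\ge1$ one can choose a zero $z_\ell$ of $1+\mu_\ell$ so that, as $\ell\to\infty$,
\begin{equation}\label{zl}
|z_\ell|=w_0\nu\,\big(1+O(\nu^{-2})\big),\qquad
\arg z_\ell=\frac{k_\ell w_1}{w_0\nu}\,\big(1+O(\nu^{-2})\big).
\end{equation}
Moreover, the following hold for large $m$, $\ell\ge m/200$ and $z\in Q_m$.

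{\rm (a)} If $\ell\ge4m$, then $|\mu_\ell(z)|\le2^{-\ell}$.

{\rm (b)} Suppose $|\Im z-\Im z_m|\le\frac14$. Then $|1+\mu_\ell(z)|\ge c\min(1,|z-z_\ell|)$ if $\ell-m$ is even,
and $|1+\mu_\ell(z)|\ge c$ if $\ell-m$ is odd.
\end{lem}

\begin{proof}
For large $\nu$ the function $\Theta_\nu$ is univalent and uniformly bi-Lipschitz on a fixed disc about $w_0$. The
points $z_{\ell,k}=\nu\,\Theta_\nu^{-1}(i\pi k/2\nu)$ with $k\equiv\ell+1\pmod 2$ are zeros of $1+\mu_\ell$. The
Taylor coefficients of $\Theta_\nu^{-1}$ at $0$ are real. Therefore, for bounded $k$,
$$
\Re z_{\ell,k}=w_0\nu\,\big(1+O(\nu^{-2})\big),\qquad \Im z_{\ell,k}=kw_1\big(1+O(\nu^{-2})\big).
$$
We take $z_\ell=z_{\ell,k_\ell}$ for large $\ell$, and any zero for the remaining $\ell$. This gives \eqref{zl}.

Now put $w=z/\nu$. Then $w$ is bounded and $\arg w=O(1/m)$, so $\Re\xi(w)=\xi(|w|)+O(1/m)$. Part (a) follows
because $\xi(1/4)<-1$. In (b) we may assume that $\frac12\le|\mu_\ell(z)|\le2$. Then $w=w_0+O(1/m)$, and by
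\eqref{debye} we have $|1+\mu_\ell(z)|\ge c\min(1,\min_k|z-z_{\ell,k}|)$, where $k\equiv\ell+1\pmod 2$ ranges over a
bounded set. Comparing imaginary parts, we see that $|z-z_{\ell,k}|\ge\frac12$ unless $k=k_m$. This proves (b).
\end{proof}

\subsection{Heat coefficients}
The method of the next proposition is that of \cite{HaZw}; see also \cite{Chr}.

\begin{prop}\label{heat}
There is a universal symmetric homogeneous polynomial $\mathcal P$ of degree four such that the resonances of an
obstacle with boundary $\Sigma$ determine the three numbers
\begin{equation}\label{invariants}
|\Sigma|,\qquad 3W(\Sigma)-16\pi\chi(\Sigma),\qquad
\int_\Sigma\big(|\nabla H|^2+\mathcal P(\kappa_1,\kappa_2)\big)\,dS .
\end{equation}
\end{prop}

\begin{proof}
The scattering determinant has the factorization
$\det\mathcal S(\lambda)=e^{ig(\lambda)}P(-\lambda)/P(\lambda)$, where $P$ is the canonical product over the
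resonances and $g$ is a polynomial; see \cite{Zw97} and \cite{HaZw}. Since
$\det\mathcal S(\lambda)\det\mathcal S(-\lambda)=1$, the derivative $g'$ is even. By the Birman--Krein formula the
relative heat trace is
$$
\frac1{2\pi i}\int_0^\infty e^{-s\lambda^2}\frac{d}{d\lambda}\log\det\mathcal S(\lambda)\,d\lambda
\ \sim\ \sum_{k\ge0}a_k\,s^{(k-3)/2}\qquad(s\to0),
$$
where $a_k$, for $k\ge1$, is the usual Dirichlet boundary coefficient. The polynomial $g$ contributes only
half-integral powers of $s$. Hence the resonances determine $a_1$, $a_3$ and $a_5$.

By \cite{BG} and the Gauss--Bonnet theorem, $a_1=-|\Sigma|/16\pi$ and
$$
a_3=-\frac1{1536\pi}\int_\Sigma(7H^2-10|L|^2)\,dS=\frac{3W-16\pi\chi}{1536\pi}.
$$
The coefficient $a_5$ is a universal multiple of $\int|\nabla L|^2$ plus the integral of a universal quartic form in
the principal curvatures \cite{BGV}. The multiple is not zero. Indeed, on the product of a plane domain with a
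circle, $a_5$ is proportional to the corresponding plane coefficient, in which $\int(d\kappa/ds)^2ds$ appears with
a non-zero factor \cite{Smi}. Finally, by Simons' identity,
\begin{equation}\label{simons}
\int_\Sigma|\nabla L|^2dS=\int_\Sigma\big(|\nabla H|^2+|L|^4-H\tr L^3\big)\,dS .
\end{equation}
This completes the proof.
\end{proof}

\section{Obstacles isoresonant to a spheroid}

For a constant $N>0$ define
$$
\JJ(\Sigma)=|\Sigma|\int_\Sigma\big(|\nabla H|^2+\mathcal P\big)\,dS+N\,W(\Sigma).
$$
This functional is invariant under rigid motions and dilations. Let $\JJ_\eps(\eta)$ be its value on the surface
parametrized by $(1+\eta)X_\eps$. On $\Sp$ the space $H^2$ is an algebra of multipliers of $H^1$, and
$H^1\subset L^4$. Therefore $\JJ_\eps(\eta)$ is real analytic near the origin of $\RR\times H^3(\Sp)$. Let $\pi_1$
denote the projection onto spherical harmonics of degree at most one.

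\begin{lem}\label{hessian}
We have $D\JJ_0(0)=0$. If $N$ is large enough, then $D^2\JJ_0(0)(\eta,\eta)\ge c\|\eta-\pi_1\eta\|_{H^3}^2$.
\end{lem}

\begin{proof}
By rotation invariance, $D\JJ_0(0)\eta$ is a multiple of $\int\eta$, and the multiple is zero by dilation
invariance. Similarly, the Hessian is diagonal in spherical harmonics, and it vanishes in degrees $0$ and $1$ by
dilation and translation invariance. Let $\ell\ge2$ and $\lambda=\ell(\ell+1)$. The first variations of $H$ and of
the trace-free part of $L$ are $-(\Delta+2)\eta$ and minus the trace-free Hessian of $\eta$. Hence, in degree
$\ell$, the Hessians of $|\Sigma|\int|\nabla H|^2$ and of $W$ are $8\pi\lambda(\lambda-2)^2$ and
$2\lambda(\lambda-2)$. The Hessian of $|\Sigma|\int\mathcal P$ is bounded on $H^2$, so it is $O(\lambda^2)$, and it
is dominated by that of $NW$ for large $N$.
\end{proof}

We fix such an $N$, and define the function $G_\eps$ on $\Sp$ by $D\JJ_\eps(0)\eta=\langle G_\eps,\eta\rangle$.

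\begin{lem}\label{gradient}
The function $G_\eps$ depends only on $y$. Given $R>0$, it extends holomorphically to $|y|\le R$ for small $\eps$,
and on this disc $G_\eps=\eps(\alpha_0+\alpha_1y)+O(\eps^2)$ with constants $\alpha_0,\alpha_1$.
\end{lem}

\begin{proof}
The first variation of $\JJ$ has the form $\int\mathcal G\,(\dot X\cdot\nn)\,dS$. Here $\mathcal G$ is a linear
combination of complete contractions of $L$ and its covariant derivatives, whose coefficients are constants or
integrals of such contractions. By \eqref{geom}, $G_\eps=\sqrt{1+\eps}\;\mathcal G\circ X_\eps$. On
$\partial E_\eps$, the components of $\nn$ lie in the ring of polynomials in $x$, $q^{-1/2}$ and
$(1+\eps)^{\pm1/2}$, and tangential differentiation preserves this ring. In view of the symmetries of $E_\eps$, it
follows that $G_\eps$ is a polynomial in $y$ and $(1+\eps y)^{-1/2}$ whose coefficients are holomorphic in $\eps$
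near $0$. So it is jointly holomorphic for $|y|\le R$ and small complex $\eps$.

By Lemma \ref{hessian}, $\mathcal G$ vanishes on the sphere. By \eqref{geom}, $\partial_\eps G_\eps|_{\eps=0}$ is
therefore the linearization of $\mathcal G$ at the sphere applied to $t^2/2$. The linearization commutes with
rotations, so the result is an affine function of $t^2$.
\end{proof}

We say that an obstacle is \emph{centered} if $\int_{\partial\OO}x\,dS=0$.

\begin{prop}\label{reduction}
Let $\OO$ be a connected, centered obstacle which is isoresonant to $E_\eps$, with $\eps$ small. Then
$\partial\OO$ is parametrized by $(1+\eta)X_\eps$, where $\eta$ is smooth and $\|\eta\|_{H^3}\to0$ as $\eps\to0$,
uniformly in $\OO$. Furthermore,
\begin{equation}\label{coercive}
c\,\|\eta\|_{H^3}^2\le|\langle G_\eps,\eta\rangle| .
\end{equation}
\end{prop}

\begin{proof}
Consider any sequence of such obstacles with $\eps\to0$, and write $\Sigma=\partial\OO$. For the first assertion
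it is enough to find a subsequence along which it holds. By Proposition \ref{heat},
$$
0\le3W(\Sigma)=3W(\partial E_\eps)+16\pi(\chi(\Sigma)-2).
$$
Since $\Sigma$ is connected and $W(\partial E_\eps)\to0$, we get $\chi(\Sigma)=2$ and
$W(\Sigma)=W(\partial E_\eps)$. Thus $\JJ(\Sigma)=\JJ(\partial E_\eps)$.

De Lellis and M\"uller \cite{DM} proved that every closed connected surface in $\RR^3$ satisfies
$\|L-b\,{\rm Id}\|_{L^2}^2\le CW(\Sigma)$ for some $b\in\RR$, with $C$ universal. Put $Y=L-b\,{\rm Id}$, so that
$\|Y\|_{L^2}\to0$. The numbers $b$ are bounded, because $\int|L|^2=W+8\pi$ and $|\Sigma|\to4\pi$. As in
\cite{KS}, we apply the Michael--Simon inequality $\|f\|_{L^2}\le C(\|\nabla f\|_{L^1}+\|Hf\|_{L^1})$ of
\cite{MS} to $f=|Y|^2$. It gives
$$
\|Y\|_{L^4}^2\le C\|Y\|_{L^2}\big(\|\nabla L\|_{L^2}+\|Y\|_{L^2}+\|Y\|_{L^4}^2\big),
$$
and hence $\|Y\|_{L^4}^2=o(1)(1+\|\nabla L\|_{L^2})$. The third invariant in \eqref{invariants}, together with
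\eqref{simons}, gives $\|\nabla L\|_{L^2}^2\le C+C\|Y\|_{L^4}^4$. It follows that $\|\nabla L\|_{L^2}$ is bounded
and $\|Y\|_{L^4}\to0$.

By Langer's theorem \cite{Lan}, a sequence of centered immersed spheres with bounded area and bounded
$\int|L|^4$ has a subsequence which, after reparametrization, converges in $C^1$ to an immersion. We may assume
that $b$ converges as well. Since $d(\nn-bx)=Y\,dx$, the vector $\nn-bx$ is constant on the limit. So the limit is
a round sphere, covered once. It has area $4\pi$ and center $0$, and $b\to1$. Consequently $\Sigma$ is a radial
graph $r=1+\zeta(\omega)$ with $\zeta\to0$ in $C^1$, and $L-{\rm Id}\to0$ in $L^4$. The integrals of all quartic
forms in $L$ now tend to their values on the unit sphere, so the third invariant and \eqref{simons} show that
$\|\nabla L\|_{L^2}\to0$.

The second fundamental form of a radial graph is
$(r^2g_{\Sp}+2\,dr\otimes dr-r\nabla^2r)/\sqrt{r^2+|\nabla r|^2}$. Solving for $\nabla^2 r$ shows that
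$\nabla^2\zeta\to0$ in $L^4$, and differentiating gives
$$
|\nabla^3\zeta|\le C|\nabla L|+C(1+|\nabla^2\zeta|)(|\nabla\zeta|+|\nabla^2\zeta|).
$$
Hence $\zeta\to0$ in $H^3$. The function $\eta$ defined by $(1+\eta)|X_\eps|=1+\zeta(X_\eps/|X_\eps|)$ has the
same property, which proves the first assertion.

Put $\delta=\|\eta\|_{H^3}$. The analytic map $\eta\mapsto(|\Sigma|,\int_\Sigma x\,dS)$ takes the same value at
$\eta$ and at $0$. For $\eps=0$ its derivative at $0$ is $\eta\mapsto(2\int\eta,\,3\int\eta\,\omega)$. Therefore
$\|\pi_1\eta\|\le C(|\eps|+\delta)\delta$. By Taylor's formula,
$$
0=\JJ_\eps(\eta)-\JJ_\eps(0)=\langle G_\eps,\eta\rangle+\tfrac12D^2\JJ_0(0)(\eta,\eta)
+O\big((|\eps|+\delta)\delta^2\big),
$$
and \eqref{coercive} follows from Lemma \ref{hessian}.
\end{proof}

\section{Scattering matrix of a spheroid}

In this section and in \S\ref{construction}, the operators $V$, $\EE$, $T$ and the determinant $F$ are those of
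$X_\eps$.

\subsection{Separation of variables}
Let $A(\gamma)=-\Delta_{\Sp}-\gamma t^2$. The following fact is classical \cite{MeSc}; we include a direct
verification.

\begin{lem}\label{commute}
The operators $\EE(\sigma)$, $V(\sigma)$ and $\Ra$ are symmetric and commute with $A(\eps\sigma^2)$, with $\Ra$, and
with rotations about the $x_3$-axis. The same is true of $T(\sigma)$.
\end{lem}

\begin{proof}
Only the commutation of $\EE$ and $V$ with $A$ requires proof. Primes will refer to the variable $\omega'$. With
$u=\sigma X_\eps(\omega)\cdot\omega'$ we have
$$
Ae^u=\big(u^2+2u-\sigma^2(1+\eps t^2+\eps t'^2)\big)e^u .
$$
This is symmetric in $\omega$ and $\omega'$, so $[A,\EE]=0$.

The kernel of $V$ is $\Phi(s)$, where $s=2-2\,\omega\cdot\omega'+\eps(t-t')^2$ and
$4s\Phi_{ss}+6\Phi_s=\sigma^2\Phi$. One computes
$$
|\nabla s|^2-|\nabla's|^2=-4\eps(t^2-t'^2)s,\qquad \Delta s-\Delta's=-6\eps(t^2-t'^2).
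$$
Hence $(A-A')\Phi=0$ off the diagonal. Thus $[A,V]$ is a local pseudodifferential operator of order at most $0$,
that is, a multiplication operator. It is also antisymmetric, so it vanishes.
\end{proof}

For $j\ge0$ let $A_j(\gamma)$ be the restriction of $A(\gamma)$ to functions of the form $S(t)\cos j\phi$. For
$j\geq1$ there is a second copy, with $\sin j\phi$, to which everything below applies equally. For real $\gamma$
the eigenvalues of $A_j(\gamma)$ are simple. We list them in increasing order as $h_{j\ell}(\gamma)$, $\ell\ge j$,
so that $|h_{j\ell}(\gamma)-\ell(\ell+1)|\le|\gamma|$. The eigenfunction $S=S_{j\ell}$ satisfies
\begin{equation}\label{angular}
\big((1-t^2)S'\big)'+\Big(h+\gamma t^2-\frac{j^2}{1-t^2}\Big)S=0 .
\end{equation}
We continue $h_{j\ell}$ and $S_{j\ell}$ to complex $\gamma$ as long as the eigenvalue remains algebraically simple.
Then $Y=S_{j\ell}\cos j\phi$ satisfies $\langle Y,Y\rangle\ne0$, and the spectral projection is
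$\langle\cdot,Y\rangle Y/\langle Y,Y\rangle$. By Lemma \ref{commute}, when $\gamma=\eps\sigma^2$ the function $Y$ is
an eigenfunction of $T(\sigma)$. We denote its eigenvalue by $\mu_{j\ell}(\sigma,\eps)$, so that
$\mu_{j\ell}(\sigma,0)=\mu_\ell(\sigma)$. Define
$$
\tau_{j\ell}(\gamma,\eps)=\int_{-1}^1t^2S_{j\ell}^2\,q^{-1}dt\Big/\int_{-1}^1S_{j\ell}^2\,q^{-1}dt .
$$
The denominator will be non-zero wherever we use this quantity.

\begin{lem}\label{transport}
For a smooth deformation of $E_\eps$ with $\dot X\cdot\nn=\eta\,X_\eps\cdot\nn$ we have
\begin{equation}\label{firstvar}
\frac{\langle\dot TY,Y\rangle}{\langle Y,Y\rangle}
=\sigma\,\partial_\sigma\mu_{j\ell}\;\frac{\langle\eta,Y^2/q\rangle}{\langle1,Y^2/q\rangle}.
\end{equation}
In particular,
\begin{equation}\label{pde}
\partial_\eps\mu_{j\ell}=\frac{\tau_{j\ell}(\eps\sigma^2,\eps)}{2(1+\eps)}\;\sigma\,\partial_\sigma\mu_{j\ell}.
\end{equation}
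\end{lem}

\begin{proof}
Both $\Ra Y$ and $V^{-1}\EE Y$ are multiples of $Y$. By Lemma \ref{holo}(b) and \eqref{geom}, the left side of
\eqref{firstvar} equals $\langle\eta,Y^2/q\rangle$ times a number independent of $\eta$. Since $T$ is symmetric,
$\langle(\partial T)Y,Y\rangle=(\partial\mu_{j\ell})\langle Y,Y\rangle$ for $\partial=\partial_\sigma$ and
$\partial=\partial_\eps$. Taking $\eta=1$ and using \eqref{scaling} identifies the number. Taking
$\eta=t^2/(2(1+\eps))$ gives \eqref{pde}.
\end{proof}

\subsection{Moments of spheroidal functions}
We need to control $\tau_{j\ell}$ when $\gamma$ is of order $\nu^2$, which is much larger than the spacing of the
eigenvalues. For $\kappa>0$ put
$$
\Gamma_\ell=\{\gamma:\ |\Re\gamma|<\kappa\nu^2,\ |\Im\gamma|<\kappa\nu\},\qquad p_{j\ell}=1-j^2/\nu^2 .
$$
Note that $1/(2\nu)\le p_{j\ell}\le1$ for $0\le j\le\ell$.

\begin{prop}\label{moments}
There are $\kappa>0$ and $\ell_0$ such that the following hold for $\ell\ge\ell_0$ and $0\le j\le\ell$.

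{\rm (a)} For real $\gamma\in2\Gamma_\ell$, the distance from $h_{j\ell}(\gamma)$ to the other eigenvalues of
$A_j(\gamma)$ is at least $\nu$.

{\rm (b)} The eigenvalue $h_{j\ell}$ continues holomorphically to $2\Gamma_\ell$ as a simple eigenvalue, whose
spectral projection has norm at most $2$.

{\rm (c)} For $\gamma\in\Gamma_\ell$ and $|\eps|\le\kappa$,
$$
\big|\tau_{j\ell}-\tfrac12p_{j\ell}\big|\le\tfrac1{20}\,p_{j\ell},\qquad
|\partial_\gamma\tau_{j\ell}|\le Cp_{j\ell}\,\nu^{-2}.
$$
\end{prop}

\begin{proof}
The constants in this proof do not depend on $\kappa$. We choose $\kappa$ small and then $\ell_0$ large. For an
eigenfunction $S$ with simple eigenvalue $h$, put $M_k=\int t^{2k}S^2dt/\int S^2dt$. Then $M_0=1$ and
$dh/d\gamma=-M_1$.

Let $D=(1-t^2)\partial_t$ and $U=(1-t^2)(h+\gamma t^2)-j^2$. By \eqref{angular} we have $D^2S+US=0$, and hence
$(D^3+4UD+2(DU))S^2=0$. Multiply by $t^n/(1-t^2)$, where $n=2k+1$, and integrate by parts. The boundary terms
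vanish, and we obtain
\begin{equation}\label{recurrence}
M_{k+1}=a_kM_k+b_kM_{k-1}+c_kM_{k+2},
\end{equation}
where, with $d_k=(n+1)\big(4h-4\gamma-n(n+2)\big)$,
$$
a_k=\frac{n(4h-4j^2-2n^2)}{d_k},\qquad b_k=\frac{n(n-1)(n-2)}{d_k},\qquad c_k=-\frac{4(n+2)\gamma}{d_k}.
$$
We use \eqref{recurrence} for $0\le k<k_0=\lfloor\nu/4\rfloor$, under the conditions $|\gamma|\le3\kappa\nu^2$ and
$|h-\nu^2|\le5\kappa\nu^2$. Then $|d_k|\ge3(n+1)\nu^2$, so $|a_k|\le2$, $|b_k|\le1$ and $|c_k|\le6\kappa$. The
partial derivatives of these coefficients in $h$ and $\gamma$ are $O(\nu^{-2})$. Moreover $b_0=0$,
$b_1=O(\nu^{-2})$, and the partial derivatives of $b_1$ are $O(\nu^{-4})$.

Give the vector $M=(M_1,\dots,M_{k_0})$ the norm $|M|_*=\max_k8^{-k}|M_k|$. The equations read
\begin{equation}\label{system}
M=\mathsf LM+\mathsf s,\qquad |\mathsf L|_*\le\tfrac28+\tfrac1{64}+48\kappa\le\tfrac12,
\end{equation}
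where the only non-zero entries of $\mathsf s$ are $a_0$, $b_1$ and $c_{k_0-1}M_{k_0+1}$, in positions $1$, $2$ and
$k_0$.

(a) For real $\gamma$ all moments lie in $[0,1]$. Let $h=h_{j\ell}$, and let $\tilde h$ be an adjacent eigenvalue,
with moments $\tilde M_k$. Both satisfy the above conditions. Subtracting the two systems \eqref{system} gives
$$
\Big|\frac{d}{d\gamma}(h-\tilde h)\Big|=|M_1-\tilde M_1|\le C\big(|h-\tilde h|\nu^{-2}+8^{-k_0}\big)
\le C\big(|h-\tilde h|+1\big)\nu^{-2}.
$$
At $\gamma=0$ the gap is at least $2\ell$. By Gronwall's inequality it stays above
$(2\ell+1)e^{-C\kappa}-1\ge\nu$.

(b) The operator $A_j(\gamma)-A_j(\Re\gamma)$ has norm at most $2\kappa\nu$. Integrate the resolvent over the circle
of radius $\nu/2$ about $h_{j\ell}(\Re\gamma)$. By (a), the result is within $O(\kappa)$ of an orthogonal projection
of rank one. This proves (b). The norm of the projection is $\int|S|^2/|\int S^2|$, so $|M_k|\le2$ on
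$2\Gamma_\ell$ for all $k$. By Cauchy's estimate, $|dM_k/d\gamma|\le1$ on $\Gamma_\ell$.

(c) Write $p=p_{j\ell}$ and $u=h-j^2$. From \eqref{system} we get $|M|_*\le C(|a_0|+\nu^{-2})$. Therefore
$$
-\frac{du}{d\gamma}=M_1=a_0+c_0M_2=\frac{u}{2\nu^2}\,\big(1+O(\kappa)\big)+O(\nu^{-2}).
$$
Since $u(0)=p\nu^2-\frac14\ge\ell$, Gronwall's inequality gives $u=p\nu^2(1+O(\kappa+\nu^{-1}))$. Thus
$$
M_1=\tfrac12p\,\big(1+O(\kappa+\nu^{-1})\big),\qquad |a_0|+|M|_*\le Cp .
$$
Now differentiate \eqref{system} along the branch $h=h_{j\ell}(\gamma)$. The derivative of $\mathsf L$ is
$O(\nu^{-2})$. The derivative of $a_0$ is $O((|M_1|+|a_0|)\nu^{-2})$, so that of $\mathsf s$ is $O(p\nu^{-2})$.
We conclude that
$$
|M_k|\le C8^kp,\qquad |dM_k/d\gamma|\le C8^kp\,\nu^{-2}\qquad(1\le k\le k_0).
$$
For $k>k_0$ these estimates follow from the bounds obtained in (b). Finally, $q=(1+\eps)(1-\eps't^2)$ with
$\eps'=\eps/(1+\eps)$, so
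$$
\tau_{j\ell}=\sum_{k\ge0}\eps'^kM_{k+1}\Big/\sum_{k\ge0}\eps'^kM_k .
$$
The denominator is $1+O(\eps)$ and the numerator is $M_1+O(\eps p)$. Both have $\gamma$-derivative $O(p\nu^{-2})$.
This proves (c).
\end{proof}

\section{A sequence of isolated resonances}

\subsection{Construction of the resonances}\label{construction}

\begin{prop}\label{isolated}
Let $\eps\ne0$ be sufficiently small. For every $m\ge1$ there are a simple zero $\sigma_m=z_m+O(\eps)$ of
$1+\mu_{mm}(\cdot,\eps)$ and a closed disc $D_m$ with center $\sigma_m$ and radius $r_m\le|\eps|$ with the following
properties.

{\rm (a)} The point $\sigma_m$ is a double zero of $F$, and is the only zero of $F$ in $D_m$. If $\Pi_{mm}$ denotes
the spectral projection of $A(\eps\sigma^2)$ onto the span of $S_{mm}\cos m\phi$ and $S_{mm}\sin m\phi$, then
$(I+T)^{-1}-(1+\mu_{mm})^{-1}\Pi_{mm}$ is holomorphic in $D_m$.

{\rm (b)} On $\partial D_m$ we have $\|(I+T)^{-1}\|\le Cm^3/|\eps|$.
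\end{prop}

\begin{proof}
Spectral projections of $A$ are taken separately for each azimuthal number $j$; we write $\Pi_{j\ell}$ for the one
belonging to $h_{j\ell}$, including both copies if $j\geq1$. In the first four steps we assume $m\ge m_0$, where
$m_0$ is large and independent of $\eps$. Put $\ell_*=\lfloor m/100\rfloor$ and $r=r_m=|\eps|/m$.

\emph{Step 1: the characteristics.} Let $\ell\ge\ell_*$. If $\eps$ is small, then $s\sigma^2\in\Gamma_\ell$ for all
$\sigma\in Q_m$ and all $s$ between $0$ and $\eps$. By \eqref{pde}, $\mu_{j\ell}(\sigma(s),s)$ is constant along the
solutions of
\begin{equation}\label{ode}
\frac{d}{ds}\log\sigma=-\frac{\tau_{j\ell}(s\sigma^2,s)}{2(1+s)} .
\end{equation}
The function $\tau_{j\ell}$ is real for real $\gamma$. Hence Proposition \ref{moments}(c) gives
$$
|\Im\tau_{j\ell}|\le Cp_{j\ell}\,\nu^{-2}\,|\Im(s\sigma^2)|\le Cp_{j\ell}\,|\eps|\arg\sigma .
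$$
Write $z=\sigma(0)$ and $\sigma=\sigma(\eps)$. Integrating the real and imaginary parts of \eqref{ode}, we obtain
\begin{equation}\label{flow}
\log\frac{|z|}{|\sigma|}=\frac{\vartheta}{4}\,\eps\,p_{j\ell}\quad\text{with }\tfrac45\le\vartheta\le\tfrac65,
\qquad\qquad \log\frac{\arg z}{\arg\sigma}=O(\eps^2p_{j\ell}).
\end{equation}
The same estimates show that a solution which starts within distance $\frac12$ of $z_m$, at $s=0$ or at $s=\eps$,
remains in $Q_m$. So there is a holomorphic map $z=Z_{j\ell}(\sigma)$ on this disc such that
$$
\mu_{j\ell}(\sigma,\eps)=\mu_\ell(Z_{j\ell}(\sigma)).
$$
Since $\partial_\sigma(\sigma\tau_{j\ell})=\tau_{j\ell}+2\gamma\partial_\gamma\tau_{j\ell}$ is bounded, we have
$Z_{j\ell}'=1+O(\eps)$. Define $\sigma_m$ by $Z_{mm}(\sigma_m)=z_m$. It is a simple zero of $1+\mu_{mm}$. Since
$p_{mm}\le1/m$, \eqref{flow} gives $\sigma_m=z_m+O(\eps)$.

\emph{Step 2: the modes with $\ell\ge\ell_*$.} We claim that, for $\sigma\in D_m$,
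\begin{equation}\label{lower}
|1+\mu_{mm}|\ge c\,|\sigma-\sigma_m|,\qquad |1+\mu_{j\ell}|\ge c\,r\quad\text{if }(j,\ell)\ne(m,m).
\end{equation}
Let $z=Z_{j\ell}(\sigma)$. By \eqref{flow}, $\Im z=\Im z_m+O(\eps)$, so Lemma \ref{ball}(b) applies. The first
inequality follows at once. For the second, it suffices to show that if $\ell-m$ is even and $|z-z_\ell|\le r$, then
$j=\ell=m$. Under these assumptions, \eqref{flow} applied to $(j,\ell)$ and to $(m,m)$ gives
\begin{align}
\log\frac{|z_\ell|}{|z_m|}&=\frac\eps4\,(\vartheta p_{j\ell}-\vartheta'p_{mm})+O(r/m),\label{modulus}\\
\log\frac{\arg z_\ell}{\arg z_m}&=O\big(\eps^2(p_{j\ell}+p_{mm})+r\big).\label{argument}
\end{align}
Put $u=\log\big((2\ell+1)/(2m+1)\big)$. Since $k_\ell=k_m$, by \eqref{zl} the left sides of \eqref{modulus} and
\eqref{argument} are $u+O(m^{-2})$ and $-u+O(m^{-2})$. From \eqref{modulus} we get
$|\eps|p_{j\ell}\le C(|u|+|\eps|/m+m^{-2})$. Inserting this in \eqref{argument} gives
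$$
|u|\le C\big(|\eps||u|+|\eps|/m+m^{-2}\big).
$$
For small $\eps$ and large $m_0$ it follows that $|u|<1/(2m)$, and so $\ell=m$. The left side of \eqref{modulus}
then vanishes. If $j<m$, then $p_{jm}\ge2p_{mm}$, so $\vartheta p_{jm}-\vartheta'p_{mm}\ge\frac25p_{mm}\ge c/m$.
Thus \eqref{modulus} gives $c|\eps|/m\le C|\eps|/m^2$, which is false for large $m_0$. This proves \eqref{lower}.

\emph{Step 3: the modes with $\ell<\ell_*$.} We treat these together, since their eigenvalues need not be simple.
Let $\sigma\in D_m$ and $\gamma=\eps\sigma^2$, so that $\Im\gamma=O(\eps m)$. For $\ell\ge\ell_*$ and $j<\ell$,
consider the vertical line $\Re h=h_{j\ell}(\Re\gamma)-\nu/2$. By Proposition \ref{moments}(a), the resolvent of
$A_j(\Re\gamma)$ has norm at most $(\nu^2/4+(\Im h)^2)^{-1/2}$ on it. Integrate the resolvent identity along the
line. We find that the spectral projections of $A_j(\gamma)$ and $A_j(\Re\gamma)$ for the left half-plane bounded by
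this line differ by $O(|\Im\gamma|/\nu)$ in norm.

Let $\Pi_*$ be the direct sum over $j<\ell_*$ of these projections of $A_j(\gamma)$, with $\ell=\ell_*$ and with both
copies included. It has finite rank and is within $O(\eps)$ of the corresponding orthogonal projection for
$A(\Re\gamma)$. Letting $\ell\to\infty$ in the same estimate shows that
\begin{equation}\label{complete}
\Pi_*+\sum_{\ell\ge\ell_*}\sum_{j\le\ell}\Pi_{j\ell}=I,
\end{equation}
with strong convergence on the functions of each fixed azimuthal number.

Let $f$ be in the range of $\Pi_*$, with $\|f\|=1$. Then $f$ is within $O(\eps)$ of a function $f_0$ satisfying
$\|\nabla f_0\|^2\le\ell_*(\ell_*+1)+2|\gamma|\le(m/90)^2$. Hence the component of $f$ in the spherical harmonics of
degree at most $n=\lfloor m/25\rfloor$ has norm at least $\frac12$. Let
$v(x)=\int e^{\sigma x\cdot\omega'}f(\omega')\,d\omega'$. On the sphere $|x|=\frac12$, the function $v$ is obtained
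by multiplying the degree $k$ component of $f$ by $4\pi i_k(\sigma/2)$, where $i_k$ is the modified spherical Bessel
function. Put $b=\frac12(\Re\sigma^2)^{1/2}\ge m/4$. The zeros of $i_k$ are purely imaginary, so its product
expansion gives $|i_k(\sigma/2)|\ge i_k(b)$. For $k\le n$ we have
$$
i_k(b)\ge i_n(b)\ge\frac{b^n}{(2n+1)!!}\ge2^n .
$$
Since $\Re\sigma^2>0$, the function $|v|^2$ is subharmonic. Its values on $|x|=\frac12$ are therefore bounded by a
constant times its integral over $\partial E_\eps$. We conclude that $\|\EE f\|\ge c\,2^n\|f\|$ on the range of
$\Pi_*$.

By Lemma \ref{commute}, this finite-dimensional space is invariant under $\EE$, $V$ and $\Ra$. Also $\|V\|\le C$.
Hence $\|Tf\|\ge c\,4^n\|f\|\ge2\|f\|$ on it, and $I+T$ has an inverse there of norm at most $1$.

\emph{Step 4: conclusion for large $m$.} By Steps 2 and 3, \eqref{complete} and Lemma \ref{ball}(a), the operator
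$I+T$ is invertible on $D_m\setminus\{\sigma_m\}$, with inverse
$$
\big((I+T)|_{\operatorname{ran}\Pi_*}\big)^{-1}\Pi_*+(I-\Pi_*)
-\sum_{\ell\ge\ell_*}\sum_{j\le\ell}\frac{\mu_{j\ell}}{1+\mu_{j\ell}}\,\Pi_{j\ell}.
$$
Here $\|\Pi_{j\ell}\|\le2$, and the terms with $\ell\ge4m$ contribute $O(1)$. There are $O(m^2)$ other terms, each of
which is $O(1/r)$ on $\partial D_m$. This proves (b). Only the term $(m,m)$ is unbounded in $D_m$, and so
$F'/F=\tr((I+T)^{-1}\partial_\sigma T)$ has residue $2$ at $\sigma_m$. This proves (a).

\emph{Step 5: the case $m<m_0$.} Let $(\sigma,\eps)$ be near $(z_m,0)$. By ordinary perturbation theory, the
eigenvalues $h_{jm}$, $0\le j\le m$, remain simple, and $\Pi=\sum_j\Pi_{jm}$ is analytic. The operator
$(I+T)(I-\Pi)+\Pi$ is invertible at $(z_m,0)$, since $z_m$ is not a zero of $1+\mu_\ell$ for $\ell\ne m$. So it has a
bounded inverse nearby. By \eqref{recurrence} with $k=0$,
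$$
\tau_{jm}(0,0)=\frac{2m(m+1)-2j^2-1}{4m(m+1)-3},
$$
and these numbers are distinct. By \eqref{pde}, the function $1+\mu_{jm}(\cdot,\eps)$ has one simple zero near $z_m$,
at $z_m(1-\frac12\eps\tau_{jm}(0,0))+O(\eps^2)$. Let $\sigma_m$ be the zero with $j=m$. Then (a) and (b) hold with
$r_m=c|\eps|$, for $c$ small enough.
\end{proof}

\subsection{First variation of the resonances}
For $m\ge1$ define
$$
f_m=S_{mm}^2/q,\qquad\text{where $S_{mm}$ is taken at }\gamma=\eps\sigma_m^2 .
$$
The normalization of $S_{mm}$ will be chosen in the next section.

\begin{prop}\label{constraints}
There is a constant $C_1\ge1$ with the following property. Let $\eps\ne0$ be sufficiently small, and let $\OO$ be a
connected, centered obstacle isoresonant to $E_\eps$. After a rotation of $\OO$, the function $\eta$ of Proposition
\ref{reduction} satisfies
$$
\left|\frac{\langle\eta,f_1\rangle}{\langle1,f_1\rangle}\right|\le C_1\|\eta\|_{H^3}^2,\qquad\qquad
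\left|\frac{\langle\eta,f_m\rangle}{\langle1,f_m\rangle}\right|\le\frac{C_1^m}{|\eps|}\,\|\eta\|_{H^3}^2\quad(m\ge2).
$$
\end{prop}

\begin{proof}
Proposition \ref{reduction} applies to every rotation of $\OO$; the rotation will be chosen at the end. We may assume
that $\delta=\|\eta\|_{H^3}>0$. For complex $s$, let $T^s$ and $F^s$ correspond to $(1+s\eta)X_\eps$. All the discs
$D_m$ lie in one sector $\Lambda$, and $H^3\subset C^1$. By Lemma \ref{holo}(a) and Cauchy's estimate,
$\|T^s-T^0\|\le Ce^{Cm}|s|\delta$ on $D_m$ whenever $|s|\delta\le c$. By Proposition \ref{isolated}(b), there is a
constant $C_2$ such that $I+T^s$ is invertible on $\partial D_m$ for
$$
|s|<R:=|\eps|\,C_2^{-m}\,\delta^{-1}.
$$
For these $s$, the function $F^s$ has exactly two zeros in $D_m$. Their sum $\Psi_m(s)$ is holomorphic, and
$|\Psi_m(s)-\Psi_m(0)|\le2|\eps|$.

If $R>1$, then $\Psi_m(1)=\Psi_m(0)$ because the two obstacles are isoresonant. The Schwarz lemma, applied with both
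zeros of $\Psi_m-\Psi_m(0)$, gives $|\Psi_m'(0)|\le2|\eps|/R^2$. If $R\le1$, then Cauchy's estimate gives
$|\Psi_m'(0)|\le2|\eps|/R\le2|\eps|/R^2$. In either case,
$$
|\Psi_m'(0)|\le2\,C_2^{2m}\,\delta^2/|\eps| .
$$
On the other hand, differentiate $\Psi_m(s)=\frac1{2\pi i}\oint_{\partial D_m}\sigma\,\partial_\sigma\log F^s\,d\sigma$
and integrate by parts. Using Proposition \ref{isolated}(a), and adding \eqref{firstvar} for the two copies of the
mode $(m,m)$, we get
\begin{equation}\label{derivative}
\Psi_m'(0)=-\frac1{2\pi i}\oint_{\partial D_m}\tr\big((I+T)^{-1}\dot T\big)\,d\sigma
=-\frac{\tr(\Pi_{mm}\dot T)}{\partial_\sigma\mu_{mm}}\bigg|_{\sigma=\sigma_m}
=-2\sigma_m\frac{\langle\eta,f_m\rangle}{\langle1,f_m\rangle}.
\end{equation}
Since $|\sigma_m|\ge c$, the second estimate follows, for every rotation of $\OO$.

To remove the factor $1/|\eps|$ when $m=1$, we encode the three zeros of $F_X$ near $z_1=1$ in a symmetric matrix, by
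means of contour moments as in \cite{Bey}. Fix a small circle about $1$. For $X$ in a fixed small ball about $X_0$ in
$C^1(\Sp,\CC^3)$, define $3\times3$ matrices by
$$
(B_k)_{ab}=\frac1{2\pi i}\oint\sigma^k\,\big\langle(\Ra+\KK_X(\sigma))^{-1}\omega_a,\omega_b\big\rangle\,d\sigma
\qquad(k=0,1).
$$
They are symmetric, bounded and holomorphic in $X$, and are real for real $X$. For the ball, $\Ra+\KK$ acts on
$\omega_a$ as $e^{2\sigma}(\sigma-1)/(\sigma+1)$, so $B_0$ is a positive multiple of the identity. After shrinking the
ball, we may therefore put $B(X)=B_0^{-1/2}B_1B_0^{-1/2}$.

The function $F_X$ has three zeros inside the circle, and $\Ra+\KK_X=(I+T_X)\Ra$. By Keldysh's theorem (see
\cite{Bey} and \cite{GS}), the singular part of $(\Ra+\KK_X)^{-1}$ inside the circle is $U(\sigma-J)^{-1}U'$, where
$J$ is a $3\times3$ Jordan matrix with these zeros as eigenvalues. Thus $B_k=U_1J^kU_2$ with $3\times3$ matrices $U_1$
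and $U_2$, which are invertible because $B_0$ is. It follows that the eigenvalues of $B(X)$ are the three zeros of
$F_X$.

For real $X$ the matrix $B(X)$ is real symmetric and depends only on the obstacle. Rotating the obstacle conjugates it
by the rotation. The matrices of $\OO$ and $E_\eps$ have the same eigenvalues, so we can rotate $\OO$ to make them
equal. The function $s\mapsto B((1+s\eta)X_\eps)$ is then bounded and holomorphic for $|s|<c/\delta$, and it has the
same value at $s=0$ and $s=1$. Hence its derivative $\dot B$ at $0$ is $O(\delta^2)$. Finally,
$\Psi_1'(0)=\tr(P\dot B)$, where $P$ is the orthogonal projection onto the eigenspace of $B(X_\eps)$ for the double
eigenvalue $\sigma_1$. The first estimate now follows from \eqref{derivative}.
\end{proof}

\section{Resonant rigidity of spheroids}

It remains to expand $G_\eps$ in the functions $f_m$. We complete this sequence by the function
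$$
f_0=\tfrac12\,H\circ X_\eps=\tfrac12\sqrt{1+\eps}\;(q^{-1/2}+q^{-3/2}),
$$
which represents the first variation of the area, up to a constant factor.

\subsection{Expansion in squares of spheroidal functions}
In this subsection $\varrho\ge2$ is fixed. The constants, and the required smallness of $\eps\neq0$, may depend on
$\varrho$.

\begin{lem}\label{wkb}
There is a holomorphic function $\varphi(y)=y\,(1+O(\eps))$ on $|y|<3\varrho$ such that, after normalization, each
$f_m$ extends to a holomorphic function of $y$ on this disc, and
$$
f_m=\varphi^m\,(1+O(\eps))
$$
uniformly in $y$ and in $m\ge0$.
\end{lem}

\begin{proof}
The case $m=0$ is clear. Let $m\ge1$, put $g=\gamma/m^2$, and assume that $g$ is small. We work in the Banach algebra
of even power series $a=\sum a_kt^k$ with norm $|a|_R=\sum|a_k|R^k$, where $R^2=1+3\varrho$. Define $\psi_g$ by
$$
\psi_g(0)=0,\qquad \psi_g'(t)=\frac{gt}{1+\sqrt{1-g(1-t^2)}} .
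$$
Then $(1-t^2)\psi_g'^2-2t\psi_g'+gt^2=0$. Substitute
$$
S=(1-t^2)^{m/2}e^{m\psi_g}(1+a),\qquad a(0)=0,\qquad h=m(m+1)+\beta
$$
into \eqref{angular} with $j=m$. The equation becomes
\begin{equation}\label{fixed}
(1-t^2)a''-2(m+1)ta'+\beta
=-2m(1-t^2)\psi_g'a'-m\big((1-t^2)\psi_g''-2t\psi_g'\big)(1+a)-\beta a .
\end{equation}
Give the pairs $(a,\beta)$ the norm $\mathcal N=|\beta|+\sum_kk(k+2m+1)|a_k|R^k$. The differential operator on the
left sends $t^k$ to $-k(k+2m+1)t^k+k(k-1)t^{k-2}$. Since $R\ge2$, the left side of \eqref{fixed} defines an
isomorphism from the space of pairs onto the algebra, whose inverse has norm at most $2$.

We have $m|ta'|_R\le\mathcal N$ and $m|a|_R\le\mathcal N$. So the right side of \eqref{fixed} consists of a constant
term of norm $O(|g|m)$, a linear term of norm $O(|g|\mathcal N)$, and a bilinear term of norm at most
$\mathcal N^2/m$. For $|g|$ below a bound independent of $m$, the contraction principle gives a solution with
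$\mathcal N\le C|g|m$, depending continuously on $g$. In particular $|a|_R\le C|g|$.

The resulting $S$ is an eigenfunction of $A_m(\gamma)$, with eigenvalue $m(m+1)$ at $\gamma=0$. The eigenvalue
$h_{mm}$ is simple along the segment from $0$ to $\eps\sigma_m^2$. By continuity, $S$ is a multiple of $S_{mm}$ along
this segment, and we normalize $S_{mm}$ to be $S$.

By \eqref{zl} and Proposition \ref{isolated}, $\sigma_m=w_0m+O(1)$. At $\gamma=\eps\sigma_m^2$ we therefore have
$g=g_0+O(\eps/m)$, where $g_0=\eps w_0^2$. Hence $m\psi_g=m\psi_{g_0}+O(\eps)$ on $|t|\le R$. All the functions
concerned are even in $t$, so they are holomorphic in $y$ for $|y|<3\varrho$. The lemma follows with
$\varphi=y\,e^{2\psi_{g_0}}$.
\end{proof}

The lemma says that the $f_m$ form a basis of Pincherle type; compare \cite{Boa}.

\begin{prop}\label{expansion}
On $\Sp$ there is a uniformly convergent expansion $G_\eps=\sum_{m\ge0}c_mf_m$, where
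$$
|c_0|+|c_1|\le C|\eps|,\qquad \sum_{m\ge2}|c_m|\varrho^m\le C\eps^2 .
$$
\end{prop}

\begin{proof}
For small $\eps$ we may use $w=\varphi(y)$ as a coordinate on the disc $|w|\le2\varrho$, and the interval
$0\le y\le1$ lies in $|w|\le\varrho$. Let $\mathcal A$ be the Banach algebra of series $\sum c_mw^m$ with norm
$\sum|c_m|\varrho^m$. By Cauchy's estimate, this norm is at most twice the supremum over $|w|\le2\varrho$. By Lemma
\ref{wkb}, the linear map $\mathcal U:w^m\mapsto f_m$ is $I+O(\eps)$ on $\mathcal A$. By Lemma \ref{gradient},
$G_\eps=\eps(\alpha_0+\alpha_1w)+O(\eps^2)$ in $\mathcal A$. Hence
$\mathcal U^{-1}G_\eps=\eps(\alpha_0+\alpha_1w)+O(\eps^2)$ as well. Its Taylor coefficients are the required $c_m$.
\end{proof}

\subsection{Uniqueness of the obstacle}

We can now prove the result announced in the introduction.

\begin{thm}\label{main}
There is an $\eps_0>0$ such that the following holds for all $|\eps|<\eps_0$. If $\OO\subset\RR^3$ is a connected
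obstacle with smooth boundary whose Dirichlet resonances, counted with multiplicity, are those of $E_\eps$, then $\OO$
is congruent to $E_\eps$.
\end{thm}

\begin{proof}
Translate $\OO$ so that it is centered. If $\eps=0$, then $G_\eps=0$, and \eqref{coercive} gives $\eta=0$.

Let $\eps\ne0$. Rotate $\OO$ as in Proposition \ref{constraints}, and put $\delta=\|\eta\|_{H^3}$. Fix
$\varrho=2C_1$, which does not depend on $\eps$. By Lemma \ref{wkb}, $|\langle1,f_m\rangle|\le C2^m$ for small $\eps$.
Proposition \ref{constraints} then gives
$$
|\langle\eta,f_1\rangle|\le C\delta^2,\qquad |\langle\eta,f_m\rangle|\le C\varrho^m\delta^2/|\eps|\quad(m\ge2).
$$
The first variation of the area at $E_\eps$ is $2\sqrt{1+\eps}\,\langle\eta,f_0\rangle$. The two boundaries have the
same area by Proposition \ref{heat}, so $|\langle\eta,f_0\rangle|\le C\delta^2$. Combining these estimates with
\eqref{coercive} and Proposition \ref{expansion}, we obtain
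$$
c\,\delta^2\le|\langle G_\eps,\eta\rangle|
\le C\big(|c_0|+|c_1|\big)\delta^2+\frac{C\delta^2}{|\eps|}\sum_{m\ge2}|c_m|\varrho^m\le C|\eps|\,\delta^2 .
$$
If $\eps$ is small enough, it follows that $\delta=0$. Thus $\OO=E_\eps$.
\end{proof}

\begin{rem}
By \eqref{scaling}, the theorem holds for every dilate of $E_\eps$, and hence for all prolate and oblate spheroids of
sufficiently small eccentricity. Connectedness of $\OO$ enters only through Proposition \ref{reduction}. The
compactness argument in that proposition also means that we obtain no numerical value for $\eps_0$. Ellipsoids with
three distinct axes are not covered, since sections 4 to 6 depend on the rotational symmetry of the model.
\end{rem}

\end{document}
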